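\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\ff}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Agr}{\operatorname{Agr}}
\newcommand{\poly}{\operatorname{poly}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\title{Forbidden intersection problems\\ with a prescribed exponent}
\author{Claude}
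\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $m(n,k,L)$ be the largest size of a family of $k$-subsets of $[n]$ whose pairwise intersections have sizes in $L$. We study the inverse problem for this function: for which real $\alpha$ are there $k$ and $L$ with $m(n,k,L)=\Theta(n^\alpha)$? In 1986, Frankl proved that every rational $\alpha\ge1$ occurs. We prove that every real $\alpha\ge 1$ computable in polynomial time occurs, and that sufficiently small exponential time is enough. This covers all algebraic numbers $\alpha\ge1$, as well as $\pi$ and $e$. Conversely, every exponent is computable in triply exponential time. The same statements hold for words of fixed length over a large alphabet. The proof turns a machine that prints the digits of a number into a sharp information inequality, and then turns this inequality into a list of intersection sizes.
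\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Given $L\subset\{0,\ldots,k-1\}$, a family $\ff$ of $k$-subsets of $[n]=\{1,\ldots,n\}$ is a \emph{$(k,L)$-system} if $|F_1\cap F_2|\in L$ for all distinct $F_1,F_2\in\ff$. In 1978, Deza, Erd\H{o}s and Frankl~\cite{DEF} began the systematic study of the following question.

\begin{problem}\label{problem: DEF}
Determine the largest size $m(n,k,L)$ of a $(k,L)$-system on $[n]$.
\end{problem}

The choice $L=\{t,\ldots,k-1\}$ gives the Erd\H{o}s--Ko--Rado problem. Omitting the single value $t-1$ gives the Erd\H{o}s--S\'os problem, which has been solved in wide ranges of parameters~\cite{FF,EKL,KZ}. There is a parallel question for codes $\ff\subset[q]^k$, where one restricts the number of coordinates in which two words agree. With one forbidden value, it was treated by Keevash, Lifshitz, Long and Minzer~\cite{KLLM} and, for short words, by Iarovikova, Noskov, Sokolov and Terekhov~\cite{INST}.

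For a general list $L$, the first thing to find is the order of magnitude. We say that $(k,L)$ has \emph{exponent} $\alpha$ if $m(n,k,L)=\Theta(n^\alpha)$ as $n\to\infty$. At this precision, sets and codes behave alike. Indeed, a code in $[q]^k$ is a $k$-partite family on $kq$ points, and every $k$-uniform family has a $k$-partite subfamily containing a constant fraction of its members. When one value is forbidden, the exponent is an integer.

\begin{theorem}[Frankl and F\"uredi~\cite{FF}]
If $1\le t\le k$ and $L=\{0,\ldots,k-1\}\setminus\{t-1\}$, then $(k,L)$ has exponent $\max\{t-1,k-t\}$.
\end{theorem}

Frankl, Ota and Tokushige~\cite{FOT} computed the exponents of almost all pairs with $k\le12$; see also the survey~\cite{FT}. Recently, Kupavskii and Terekhov~\cite{KT} related the growth of $m(n,k,L)$ to closure systems and almost entropic matroids, and Tokushige~\cite{Tok} found counterexamples to F\"uredi's conjecture on exponents. Our subject is the inverse question.

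\begin{problem}\label{problem: inverse}
Which real numbers are exponents of pairs $(k,L)$?
\end{problem}

By the sunflower lemma, $m(n,k,L)$ is either bounded or at least linear, so only $\alpha\ge1$ is of interest. The classical result on Problem~\ref{problem: inverse} is forty years old.

\begin{theorem}[Frankl~\cite{Fra}]\label{theorem: Frankl}
Every rational number $\alpha\ge1$ is the exponent of some pair $(k,L)$.
\end{theorem}

We know of no published result that realizes a prescribed irrational number. Some restriction is unavoidable, since there are countably many pairs $(k,L)$. To describe it, say that $\alpha$ is \emph{computable in time $T(j)$} if a multitape Turing machine, given $j$, finds within $T(j)$ steps an integer at distance at most $1$ from $2^j\alpha$.

\begin{proposition}\label{proposition: converse}
Every exponent is computable in time $2^{2^{2^{O(j)}}}$.
\end{proposition}

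\begin{proof}
We have $\log_2m(2^M,k,L)=\alpha M+O(1)$. Take $M=2^{j+C}$ for a large constant $C$, and find $m(2^M,k,L)$ by exhaustive search.
\end{proof}

Our main result says that the only obstructions are of this computational kind.

\begin{theorem}\label{theorem: main}
There is an absolute constant $c>0$ with the following property. If a real number $\alpha\ge1$ is computable in time $O(2^{cj})$, then there exist $k$ and $L\subset\{0,\ldots,k-1\}$ such that
\[
m(n,k,L)=\Theta(n^\alpha).
\]
Equivalently, the largest code in $[q]^k$ whose pairwise agreements have sizes in $L$ has $\Theta(q^\alpha)$ words.
\end{theorem}

Algebraic numbers are computable in polynomial time by bisection, and the classical constants are computable in polynomial time from their series.

\begin{corollary}
Every real algebraic number $\alpha\ge1$ is the exponent of some pair $(k,L)$. So are $\pi$, $e$ and $\log_23$.
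\end{corollary}

\noindent\textbf{\textit{Remark.}} There is a gap between the running times in Proposition~\ref{proposition: converse} and Theorem~\ref{theorem: main}, and we do not determine the exact complexity class of the set of exponents. Our values of $k$ are enormous, and we have not tried to reduce them.

\medskip

The proof has three parts. First, we construct a linear inequality between entropies, valid for all random variables, whose best constant is the number printed by a given machine. Second, we convert this inequality into an extremal problem in which the allowed \emph{sets} of agreement are prescribed. Third, we enforce these sets by prescribing only their \emph{sizes}. The third part changes the exponent, by an amount that depends on the size of the construction. We compensate for this by putting the leading digits of $\alpha$ into a large rigid frame and letting a much smaller machine supply all the remaining digits.

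Several ideas come from earlier work. The frame is based on Frankl's construction for Theorem~\ref{theorem: Frankl}, and its analysis starts from F\"uredi's structure theorem~\cite{Fur}. The closest work on the entropy side is~\cite{KT}; entropy bounds for codes with functional dependencies are also standard in database theory~\cite{GLVV}. Conditionally independent copies were used to prove information inequalities by Zhang and Yeung~\cite{ZY} and were iterated by Mat\'u\v{s}~\cite{Mat}. Encoding maps by sums of independent variables goes back to von Staudt constructions, and it is used for entropies in~\cite{KY,Li,Yas}. We make computations reversible by recording their history, following Bennett~\cite{Ben}.

Sections~\ref{section: notation} and~\ref{section: preliminaries} contain notation and tools. In Section~\ref{section: words}, we encode inequalities between functions on words by entropies. In Section~\ref{section: closure}, we construct closure systems whose exponent is prescribed up to an integer. Section~\ref{section: transfer} passes from closure systems to $(k,L)$-systems. Theorem~\ref{theorem: main} is deduced in Section~\ref{section: main proof}.

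\section{Notation}\label{section: notation}

Logarithms are binary. We write $\poly(z)$ for a quantity bounded by $(z+2)^C$, where $C$ is an absolute constant. For a tuple $x$ and a set $S$ of indices, $x_S$ is the corresponding subtuple. A \emph{code} is a set of tuples with a common finite index set, and
\[
\Agr(x,y)=\{i: x_i=y_i\}.
\]
For a finite alphabet $\Sigma$, we denote by $\Sigma^*$ the set of finite words, by $|u|$ the length of a word $u$, and by $\eps$ the empty word. We put $\Sigma_0=\Sigma\cup\{\eps\}$.

All random variables take finitely many values. Entropy and mutual information are denoted by $H$ and $I$. An \emph{entropy form} in $X=(X_1,\ldots,X_v)$ is an expression
\[
\Phi(X)=\sum_{S\subset[v]}c_SH(X_S),\qquad c_S\in\mathbb Z,
\]
and its norm is $\|\Phi\|=\sum_S|c_S|$. A tuple $X$ is \emph{linear} if its components are linear images of one uniformly random vector over $\mathbb F_2$. Entropies of a linear tuple are ranks of linear maps.

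\section{Preliminaries}\label{section: preliminaries}

\subsection{Entropy}

We freely use the chain rule, the data processing inequality, and the bound $H(X|Y)\le H(X|Z)+H(Z|Y)$. A linear inequality between entropies that holds for all tuples remains true if every entropy is conditioned on one more variable, by averaging over its values. We also need the weighted form of Shearer's inequality.

\begin{lemma}[\cite{CGFS}]\label{lemma: Shearer}
Let $X=(X_1,\ldots,X_N)$, and let $\mu_U\ge0$, $U\subset[N]$, satisfy $\sum_{U\ni j}\mu_U\ge1$ for every $j$. Then $H(X)\le\sum_U\mu_UH(X_U)$. In particular, for each $d\le N$ some $d$-set $U$ has $H(X_U)\ge\frac dNH(X)$.
\end{lemma}

\subsection{Closure systems}

A \emph{closure system} on a finite set $\Omega$ is a family $\cM\subset2^\Omega$ that contains $\Omega$ and is closed under intersection. Its members are \emph{flats}. The join $A\vee B$ is the smallest flat containing $A\cup B$, and the empty join is the smallest flat. A flat is \emph{principal} if it is the smallest flat containing some element of $\Omega$. An \emph{$\cM$-code} is a code indexed by $\Omega$ in which every set $\Agr(x,y)$ is a flat. In such a code, $x_{A\cup B}$ determines $x_{A\vee B}$.

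Closure systems enter Problem~\ref{problem: DEF} through the following part of F\"uredi's theorem.

\begin{theorem}[F\"uredi~\cite{Fur}]\label{theorem: Furedi}
For every $k$ there is $c_k>0$ such that every nonempty $\ff\subset\binom{[n]}k$ has a $k$-partite subfamily $\ff^*$, $|\ff^*|\ge c_k|\ff|$, with the following property. If $\ff^*$ is viewed as a code in $[n]^k$, then $\{\Agr(x,y):x,y\in\ff^*\}$ is a closure system on $[k]$.
\end{theorem}

It is convenient to include conditioning in the definition of an exponent.

\begin{definition}
A closure system $\cC$ on $[r]$ has \emph{exponent} $\theta$ if the following hold.
\begin{itemize}
\item[(E1)] If, for every value of $Y$, the conditional support of $X=(X_1,\ldots,X_r)$ is a $\cC$-code, then $H(X|Y)\le\theta\max_iH(X_i|Y)$.
\item[(E2)] There are $\cC$-codes in $[q]^r$ of size $\Omega(q^\theta)$ as $q\to\infty$.
\end{itemize}
\end{definition}

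By (E1), every $\cC$-code in $[q]^r$ has at most $q^\theta$ words. Adding a \emph{free element}, that is, passing to $\{S\subset[r+1]:S\cap[r]\in\cC\}$, increases the exponent by $1$.

\subsection{M\"obius inversion}

Fix a closure system $\cM$ on $\Omega$. For a flat $B$, let $\chi_B$ be the function on $\cM$ equal to $1$ on flats containing $B$ and to $0$ elsewhere. Then $\chi_B\chi_{B'}=\chi_{B\vee B'}$. Every $g:\cM\to\mathbb Z$ has a unique expansion $g=\sum_B\widehat g(B)\chi_B$, and the coefficients are integers. We use three immediate facts.

\begin{itemize}
\item[(M1)] If $g(A)=|A|$, then $\widehat g(B)$ counts the elements whose smallest containing flat is $B$. Hence $\widehat g(B)\ne0$ exactly when $B$ is principal.
\item[(M2)] If $Y$ is a flat and $g(A)=g(A\cap Y)$ for all flats $A$, then $\widehat g$ is supported on the subflats of $Y$.
\item[(M3)] For flats $B_1,\ldots,B_p$, we have
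\[
\sum_{\varnothing\ne J\subset[p]}(-1)^{|J|-1}g\Big(\bigcap_{i\in J}B_i\Big)=\sum_{B:\ B\subset B_i\text{ for some }i}\widehat g(B).
\]
\end{itemize}

The next lemma shows that the leading digit of a size function is itself a counting function.

\begin{lemma}\label{lemma: leading digit}
Let $Z\subset\Omega$, and let $g:\cM\to\mathbb Z$ satisfy $g\le N$. Suppose that
\[
\big||A\cap Z|-Wg(A)\big|\le R\quad\text{for all }A\in\cM,
\]
where $W>2^{N+2}R$. Then $g$ is a sum of $g(\Omega)$ functions $\chi_B$, with repetitions allowed.
\end{lemma}

\begin{proof}
Since $Wg\ge-R$, we have $g\ge0$. We must show that $\widehat g\ge0$. Otherwise, take a minimal flat $A$ with $\widehat g(A)<0$. The coefficients of its proper subflats are nonnegative integers with sum at least $g(A)+1$. Choose $p\le N+1$ of these subflats, $B_1,\ldots,B_p$, whose coefficients already sum to at least $g(A)+1$. Inclusion--exclusion and (M3) give
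\[
|A\cap Z|\ge\Big|Z\cap\bigcup_iB_i\Big|\ge W(g(A)+1)-2^{N+1}R>Wg(A)+R,
\]
a contradiction.
\end{proof}

\section{Inequalities on words and entropies}\label{section: words}

In this section we show that finitely many entropies can control a function on the infinite set $\Sigma^*$.

\begin{definition}
A \emph{word system} consists of a finite alphabet $\Sigma$, finitely many unknown functions $f_a:\Sigma^*\to\mathbb R_{\ge0}$, and finitely many constraints of the form
\begin{equation}\label{eq: constraint}
\sum_{a\in A}f_a(s_aut_a)\le\sum_{b\in B}f_b(s_but_b)\qquad\text{for all }u\in\Sigma^*.
\end{equation}
Here $A$ and $B$ are disjoint sets of indices, and the prefixes and suffixes $s_a,t_a,s_b,t_b\in\Sigma_0$ may depend on the constraint. The \emph{size} of the system is the total number of letters, unknowns and constraints. The \emph{weight} of a solution is $\sum_{a,u}(|u|+1)f_a(u)$.
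\end{definition}

\begin{theorem}\label{theorem: encoding}
For every word system of size $\sigma$, there is an entropy form $D\ge0$ with $\|D\|\le\poly(\sigma)$ in a tuple $X$ of $\poly(\sigma)$ variables, including variables $O_a,R_a$ for each unknown $f_a$, such that the following hold.
\begin{itemize}
\item[(a)] For every integer-valued solution of finite weight $M$, there is a linear $X$ with $D(X)=0$, $H(X)\le2M$, and $H(O_a|R_a)=f_a(\eps)$ for all $a$.
\item[(b)] For every $X$, there are bounded functions $f_a\ge0$ with $f_a(\eps)=H(O_a|R_a)$ that satisfy each constraint~\eqref{eq: constraint}, at each $u$, up to an additive error $(|u|+1)D(X)$.
\end{itemize}
\end{theorem}

We define $D$ in Step~1. In Step~2, we prove (a) using shift registers: a bit travels from one end of a register to the other exactly when a specified word is read. In Step~3, we imitate this process for an arbitrary $X$ by a Markov chain. Steps~4 and~5 verify the constraints.

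\begin{proof}
\textbf{Step 1.} Let $\omega$ be a tuple with components $V_a$, $R_{a,s}$, $O_{a,s}$ for every index $a$ and every $s\in\Sigma_0$, and a component $W_e$ for every constraint $e$. Write $R_a=R_{a,\eps}$ and $O_a=O_{a,\eps}$. The tuple $X$ consists of $\omega$, a second tuple $\omega'$ with the same indexing, and variables $Z_s$, $s\in\Sigma_0$. For a constraint $e$ as in~\eqref{eq: constraint}, put $R_A=(R_{a,s_a})_{a\in A}$ and $O_A=(O_{a,t_a})_{a\in A}$, and similarly for $B$.

Let $\Delta$ be the sum of the following nonnegative quantities. Here $v$ runs over the components of $\omega$, $s$ over $\Sigma$, $t$ over $\Sigma_0$, and $e$ over the constraints. The index $a$ is arbitrary, except that $a\in A$ in the last line.
\begin{align}
&I(\omega;Z_\eps),\quad I(\omega';Z_\eps),\quad H(v|v',Z_\eps),\quad H(v'|v,Z_\eps);\tag{D0}\\
&I(\omega;Z_s);\tag{D1}\\
&H(V_a'|V_a,Z_s),\quad H(W_e'|W_e,Z_s),\quad H(O_{a,t}|V_a);\tag{D2}\\
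&H(O_a'|O_{a,s},Z_s),\quad H(O_{a,s}|O_a',Z_s);\tag{D3}\\
&H(R_{a,s}'|R_a,Z_s),\quad I(V_a';R_a,Z_s\,|\,R_{a,s}');\tag{D4}\\
&H(O_A|O_B,W_e),\quad I(V_a;V_{A\setminus\{a\}},R_A,R_B,W_e\,|\,R_{a,s_a}).\tag{D5}
\end{align}
We take $D=C\sigma^2\Delta$, where the integer $C$ is a sufficiently large absolute constant.

\medskip
\textbf{Step 2.} Fix an integer-valued solution of weight $M$. For each $a$ and $u$, take $f_a(u)$ \emph{registers} of type $a$ with label $u$, each having cells $0,\ldots,|u|$. There are $M$ cells in total. For $s,t\in\Sigma_0$, the \emph{$s$-entry} of a register is its cell $|s|$, provided its label $u$ starts with $s$. Its \emph{$t$-exit} is its cell $|u|-|t|$, provided $u$ ends with $t$.

Let $\xi,\xi'$ be independent uniform assignments of bits to all cells. For $s\in\Sigma$, define a linear map $T_s$ as follows. In $T_s\xi$, cell $i\ge1$ of a register receives the bit from cell $i-1$ if the $i$th letter of its label is $s$. All other cells receive $0$. Let $T_\eps$ be the identity, and put
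\[
Z_s=\xi'+T_s\xi,\qquad s\in\Sigma_0.
\]
Let $V_a$ consist of all bits of $\xi$ in registers of type $a$. Among these, $O_{a,t}$ consists of the bits in $t$-exits, and $R_{a,s}$ consists of all bits except those in $s$-entries.

To define $W_e$, use~\eqref{eq: constraint} to match, for every $u$, the registers of types $a\in A$ with labels $s_aut_a$ injectively to registers of types $b\in B$ with labels $s_but_b$. For each matched pair, $W_e$ contains the $|u|+1$ sums of corresponding bits, from the entries to the exits. For each $a\in A\cup B$, it also contains every bit of $V_a$ that precedes an $s_a$-entry or lies in a register with no $s_a$-entry. Finally, $\omega'$ is obtained by applying the same linear maps to $\xi'$.

The quantities (D0) and (D1) clearly vanish. Given $Z_s$, knowing a component $v'=v(\xi')$ is equivalent to knowing $v(T_s\xi)$. By construction, $V_a(T_s\xi)$ and $W_e(T_s\xi)$ are functions of $V_a$ and $W_e$, respectively. Also, $O_a(T_s\xi)$ is $O_{a,s}$ padded with zeros. This gives (D2) and (D3).

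Next, $R_{a,s}(T_s\xi)$ uses no bit from a cell numbered $0$, so it is a function of $R_a$. Given $R_a$ and $Z_s$, the bits of $V_a'$ in $s$-entries are still independent and uniform. This gives (D4).

For $a\in A$, a bit in a $t_a$-exit either belongs to $W_e$, or its sum with a bit of $O_B$ does. A bit in an $s_a$-entry can appear in $(V_{A\setminus\{a\}},R_A,R_B,W_e)$ only in a sum with the entry bit of the matched register, and the latter bit appears nowhere else. This gives (D5).

Finally, $H(O_a|R_a)$ counts the registers of type $a$ whose last cell is cell $0$. There are $f_a(\eps)$ of them, which proves (a).

\medskip
\textbf{Step 3.} Now let $X$ be arbitrary. The tuples $\omega$ and $\omega'$ need not have the same distribution, and we first repair this. Fix $s\in\Sigma$. Adjoin variables $(\bar Z,\omega^+)$ that are conditionally independent of $X$ given $\omega'$, in such a way that $(\omega',\bar Z,\omega^+)$ is distributed as $(\omega',Z_\eps,\omega)$. Put $\zeta_s=(Z_s,\bar Z)$.

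We have $I(X;\bar Z)=I(\omega';Z_\eps)$. Together with the other terms of (D0), this gives, for all sets $S,S'$ of components,
\[
\big|H(\omega_S,\omega^+_{S'}|\zeta_s)-H(\omega_S,\omega'_{S'}|Z_s)\big|\le\Delta,
\qquad
\big|H(\omega^+_{S'})-H(\omega'_{S'})\big|\le\Delta.
\]
Consequently, each quantity in (D1)--(D4) is at most $5\Delta$ after replacing $(\omega',Z_s)$ by $(\omega^+,\zeta_s)$. From now on we refer to these quantities in this form. Note that $\omega^+$ has exactly the distribution of $\omega$.

For a word $u=u_1\ldots u_j$, we can therefore form a chain
\[
\omega(0),\ \zeta(1),\ \omega(1),\ \ldots,\ \zeta(j),\ \omega(j)
\]
in which $(\omega(i-1),\zeta(i),\omega(i))$ is distributed as $(\omega,\zeta_{u_i},\omega^+)$, and $(\zeta(i),\omega(i))$ is conditionally independent of all earlier variables given $\omega(i-1)$. Each segment of this chain is the chain of the corresponding subword. Write $\zeta=(\zeta(1),\ldots,\zeta(j))$, and for $s,t\in\Sigma_0$ define
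\[
g_a(s,u,t)=H\big(O_{a,t}(j)\,\big|\,R_{a,s}(0),\zeta\big),\qquad f_a(u)=g_a(\eps,u,\eps).
\]
Then $0\le f_a\le H(O_a)$ and $f_a(\eps)=H(O_a|R_a)$.

Below, $\approx$ means equality up to $O((j+1)\Delta)$, with an absolute implied constant. Let $\Pi_i$ be the part of the chain up to and including $\omega(i)$, and let $\zeta_{>i}=(\zeta(i+1),\ldots,\zeta(j))$. The chain rule, the Markov property and (D1) give
\begin{equation}\label{eq: past and future}
I(\Pi_i;\zeta_{>i})\le\sum_{i'>i}I\big(\omega(i'-1);\zeta(i')\big)\approx0.
\end{equation}
Iterating (D2), we get
\begin{equation}\label{eq: propagation}
H\big(O_{a,t}(j)\,\big|\,V_a(i),\zeta_{>i}\big)\approx0,\qquad H\big(W_e(j)\,\big|\,W_e(0),\zeta\big)\approx0.
\end{equation}

\begin{claim}\label{claim: irrelevant}
Let $R,R^*$ be functions of $\Pi_i$ with $I(V_a(i);R^*|R)\approx0$. Then
\[
H\big(O_{a,t}(j)\,\big|\,R,\zeta_{>i}\big)\approx H\big(O_{a,t}(j)\,\big|\,R,R^*,\zeta_{>i}\big).
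\]
\end{claim}

Indeed, the difference is $I(O_{a,t}(j);R^*|R,\zeta_{>i})$, which is at most
\[
H\big(O_{a,t}(j)\,\big|\,V_a(i),\zeta_{>i}\big)+I(V_a(i);R^*|R)+I(\Pi_i;\zeta_{>i})\approx0.
\]

\medskip
\textbf{Step 4.} We show that
\begin{equation}\label{eq: shifts}
f_a(sut)\approx g_a(s,u,t)\qquad\text{for all }s,t\in\Sigma_0.
\end{equation}
First let $t\in\Sigma$, and consider the chain of $ut$. Let $\zeta$ still denote $(\zeta(1),\ldots,\zeta(j))$. By (D3) and then by~\eqref{eq: past and future},
\[
g_a(s,ut,\eps)\approx H\big(O_{a,t}(j)\,\big|\,R_{a,s}(0),\zeta,\zeta(j+1)\big)\approx g_a(s,u,t).
\]
Next let $s\in\Sigma$, and consider the chain of $su$. Put $R^*=(R_a(0),\zeta(1))$ and $R=R_{a,s}(1)$. By (D4), we have $H(R|R^*)\approx0$ and $I(V_a(1);R^*|R)\approx0$. Hence, by Claim~\ref{claim: irrelevant},
\[
g_a(\eps,su,t)\approx H\big(O_{a,t}(j+1)\,\big|\,R,R^*,\zeta_{>1}\big)\approx H\big(O_{a,t}(j+1)\,\big|\,R,\zeta_{>1}\big)=g_a(s,u,t).
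\]
These two relations imply~\eqref{eq: shifts}.

\medskip
\textbf{Step 5.} Fix a constraint $e$, and consider the chain of $u$. Put $R^*=(R_A(0),R_B(0),W_e(0))$. By Claim~\ref{claim: irrelevant} and (D5), for each $a\in A$ we have
\[
g_a(s_a,u,t_a)\approx H\big(O_{a,t_a}(j)\,\big|\,V_{A\setminus\{a\}}(0),R^*,\zeta\big).
\]
Thus, up to a total error $O(\sigma^2(j+1)\Delta)$,
\begin{align*}
\sum_{a\in A}g_a(s_a,u,t_a)
&\le\sum_{a\in A}H\big(O_{a,t_a}(j)\,\big|\,O_{A\setminus\{a\}}(j),R^*,\zeta\big)\\
&\le H\big(O_A(j)\,\big|\,R^*,\zeta\big)
\le H\big(O_B(j)\,\big|\,R^*,\zeta\big)
\le\sum_{b\in B}g_b(s_b,u,t_b).
\end{align*}
The first inequality uses~\eqref{eq: propagation}, and the second follows from the chain rule. The third uses (D5) and~\eqref{eq: propagation}, and the last is subadditivity. Together with~\eqref{eq: shifts}, this proves (b).
\end{proof}

\section{Closure systems with a prescribed exponent}\label{section: closure}

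\subsection{Reversible machines}

Word systems can follow a computation that acts on the two ends of a word.

\begin{definition}
A \emph{machine} has a finite set of states, a finite alphabet $\Sigma$, and finitely many rules of the form
\[
(p,sut)\to(p',s'ut'),
\]
where $p,p'$ are states and $s,t,s',t'\in\Sigma_0$. A \emph{configuration} is a pair consisting of a state and a word. Each rule and each $u\in\Sigma^*$ define a \emph{move} between two configurations. Some rules \emph{print} a fixed digit from $\{1,\ldots,11\}$. The machine starts at a configuration $(p_0,\eps)$.

The machine is \emph{reversible} if at most one move leaves and at most one move enters each configuration, and no move enters $(p_0,\eps)$. Its \emph{size} is the total number of states, letters and rules.
\end{definition}

\begin{lemma}\label{lemma: simulation}
Fix a multitape Turing machine. Suppose that on input $v$ it prints digits $b_1,b_2,\ldots\in\{1,\ldots,11\}$, the $j$th of them at time $S_j$. Then some reversible machine of size $O(|v|+1)$ prints the same sequence, the $j$th digit within $O((S_j+|v|)^4)$ moves. The implied constants do not depend on $v$.
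\end{lemma}

\begin{proof}
By the standard simulation, at the cost of a quadratic slowdown we may use a deterministic automaton with two stacks that have bottom markers. Each of its states names a stack. An instruction, determined by the state and the top letter of that stack, replaces this letter by a word, changes the state, and possibly prints a digit.

We store the stacks $w_1,w_2$ and a history $h$ in the word $\#w_1\#w_2\#h$, with the tops on the right. Let $\Sigma$ consist of the stack letters, the names of the instructions, and two new letters $\#$ and $*$. With fresh states $p',p''$, the rules
\[
(p,\#u)\to(p',\#u),\qquad (p',us)\to(p',su)\ \ (s\ne\#),\qquad (p',u\#)\to(p'',\#u)
\]
move the last of the three blocks to the front. Call this a rotation.

To simulate a step, start at the current state of the automaton and rotate once or twice, so that the required stack is last. Delete the last letter. This identifies the instruction, and from here on we use fresh states for each instruction. Append the replacement word letter by letter, and rotate twice or once to restore the order of the blocks. Finally, append the name of the instruction, enter the next state of the automaton, and print the digit if there is one. The initial word is written by a chain of $O(|v|+1)$ fresh states, ending with the history letter $*$.

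Distinct rules leaving a state require distinct last letters. Distinct rules entering a state produce distinct first letters (inside a rotation) or distinct last letters (at a state of the automaton). So the machine is reversible. Each step takes a number of moves linear in the length of the word, which gives a second quadratic slowdown.
\end{proof}

Suppose that a reversible machine prints infinitely many digits $b_1,b_2,\ldots$, the $j$th of them on move $T_j$. We define its \emph{value} and its \emph{cost} as
\[
\tau=\sum_{j\ge1}b_j4^{-j},\qquad\beta=\sum_{j\ge1}2^{-j}T_j^2.
\]
The goal of this section is the following theorem. It follows at once from Lemmas~\ref{lemma: sharp inequality} and~\ref{lemma: conversion} below.

\begin{theorem}\label{theorem: closure}
Consider a reversible machine of size $\sigma$, value $\tau$ and finite cost $\beta$. There is a closure system on $\poly(\sigma+\beta)$ elements with exponent $E+\tau$, where $E$ is an integer and $0\le E\le\poly(\sigma+\beta)$.
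\end{theorem}

\subsection{A sharp information inequality}

\begin{lemma}\label{lemma: sharp inequality}
Under the assumptions of Theorem~\ref{theorem: closure}, there are an entropy form $\Phi$ in $X=(X_1,\ldots,X_v)$ and a positive integer $\Gamma$, with $v,\Gamma,\|\Phi\|\le\poly(\sigma+\beta)$, such that
\begin{itemize}
\item[(i)] $\Phi(X)\le\tau H(X_1|X_2)$ for every $X$;
\item[(ii)] for every positive integer $M$, some linear $X$ satisfies
\[
H(X_1|X_2)=M,\qquad H(X)\le\Gamma M,\qquad\Phi(X)\ge\tau M-12.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Consider two unknown functions $x,y$ on configurations, that is, two functions on $\Sigma^*$ for each state. For every move $\kappa\to\kappa'$, impose
\begin{equation}\label{eq: machine constraints}
\begin{aligned}
y(\kappa')&\le y(\kappa),&x(\kappa)&\le x(\kappa')&&\text{if it prints nothing},\\
2y(\kappa')&\le y(\kappa),&2x(\kappa)&\le b\,y(\kappa')+x(\kappa')&&\text{if it prints }b.
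\end{aligned}
\end{equation}
Each rule gives two constraints, each with at most $14$ terms counted with multiplicity. To bring them to the form~\eqref{eq: constraint}, replace every occurrence of a term $f(sut)$ by a fresh unknown $g(u)$. Add the constraint $f(sut)\le g(u)$ for a term on the left, and $g(u)\le f(sut)$ for a term on the right. We obtain a word system of size $O(\sigma)$.

Apply Theorem~\ref{theorem: encoding}. Let $O_x,R_x,O_y,R_y$ be the variables corresponding to the unknowns $x(p_0,\cdot)$ and $y(p_0,\cdot)$. Put $X_1=O_y$, $X_2=R_y$, and
\[
\Phi=H(O_x|R_x)-390\lceil\beta\rceil D.
\]

To prove (i), take the functions from Theorem~\ref{theorem: encoding}(b). On move $T$ of the run, the word $u$ has length at most $2(T-1)$. So~\eqref{eq: machine constraints} holds there up to an error $30TD$. Let $x_j,y_j$ be the values just after the $j$th digit is printed, and let $x_0,y_0$ be the initial values. Then
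\[
y_j\le2^{-j}y_0+30T_j^2D,\qquad x_{j-1}\le\tfrac12(b_jy_j+x_j)+30T_j^2D.
\]
Iterate the second inequality. As $x$ is bounded and $b_j\le11$, we get
\[
x_0\le\sum_{j\ge1}2^{-j}b_jy_j+60\beta D\le\tau y_0+390\beta D.
\]
Since $x_0=H(O_x|R_x)$ and $y_0=H(X_1|X_2)$, this proves (i).

To prove (ii), put $y_j=\lfloor2^{-j}M\rfloor$. Put $x_j=0$ when $2^j>M$, and define the remaining $x_j$ backwards by
\[
x_{j-1}=\big\lfloor(b_jy_j+x_j)/2\big\rfloor.
\]
Assign the values $x_j,y_j$ to the configurations of the run at which exactly $j$ digits have been printed, and assign zero to all configurations off the run. By reversibility, the run visits no configuration twice, and every move incident to the run is a move of the run. Hence~\eqref{eq: machine constraints} holds exactly. We have
\[
x_0\ge\sum_{j\ge1}2^{-j}(b_jy_j-1)\ge\tau M-12,\qquad x_j\le4\cdot2^{-j}M.
\]
At most $T_{j+1}$ configurations receive the values $x_j,y_j$, and their words have length less than $2T_{j+1}$. The weight of $x$ and $y$ together is therefore at most
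\[
\sum_{j\ge0}5\cdot2^{-j}M\cdot2T_{j+1}^2=20\beta M.
\]
Setting $g(u)=f(sut)$ for each fresh unknown multiplies the weight by $O(\sigma)$. Now (ii) follows from Theorem~\ref{theorem: encoding}(a).
\end{proof}

\subsection{From an inequality to a closure system}

\begin{lemma}\label{lemma: conversion}
Suppose that $\tau>0$, and that $\Phi$ and $\Gamma$ satisfy \textup{(i)} and \textup{(ii)} of Lemma~\ref{lemma: sharp inequality}. Then some closure system on $\poly(v+\Gamma+\|\Phi\|)$ elements has exponent $\Gamma\|\Phi\|+\tau$.
\end{lemma}

\begin{proof}
Put $J=\|\Phi\|$. Applying $H(X_S)=H(X)-H(X|X_S)$ to each positive term, write
\[
\Phi(X)=A\,H(X)-\sum_{j=1}^JH(X_{S_j}|X_{S'_j}).
\]
The integer $A$ is positive by (ii).

For each $l\in[A]$, take a tuple $X^l=(X^l_1,\ldots,X^l_v)$, where each $X_i^l$ is a block of $\Gamma$ coordinates, and one more coordinate $Q^l$. For $j\in[J]$ and $g\in[\Gamma]$, take coordinates $Y^l_{jg}$ and $P^l_{jg}$ for each $l$, and a single coordinate $Z_{jg}$. Write $Y^l_j=(Y^l_{jg})_{g\in[\Gamma]}$. Let $\cC$ consist of the sets of coordinates closed under the implications
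\[
(X_2^l,Q^l)\Rightarrow X_1^l,\quad
(X^l_{S_j'},Y^l_j)\Rightarrow X^l_{S_j},\quad
X^l\Rightarrow(Q^l,Y^l_j),\quad
P^l_{jg}\Leftrightarrow(Y^l_{jg},Z_{jg}).
\]
This is a closure system. A code is a $\cC$-code exactly when, in each implication, the premise determines the conclusion.

We verify (E1). All entropies in this paragraph are conditioned on the extra variable in (E1), which we omit from the notation. Let $M$ be the largest entropy of a coordinate. For every $l$, the implications give $H(X^l_1|X^l_2)\le M$ and
\[
H(Z_{jg}|X^1,\ldots,X^A)\le M-H(Y^l_{jg}),\qquad\sum_gH(Y^l_{jg})\ge H(X^l_{S_j}|X^l_{S_j'}).
\]
The tuples $X^l$ and the coordinates $Z_{jg}$ determine the whole word. Averaging the last two bounds over $l$, we see that its entropy is at most
\[
\sum_lH(X^l)+\Gamma JM-\frac1A\sum_{l,j}H(X^l_{S_j}|X^l_{S'_j})
=\Gamma JM+\frac1A\sum_l\Phi(X^l)\le(\Gamma J+\tau)M.
\]

For (E2), let $M=\lfloor\log q\rfloor$, so that a coordinate can hold $M$ bits. Let the $X^l$ be independent copies of the linear tuple from (ii). Each component fits into its block. Let $Q^l$ consist of $M$ linear forms in $X^l$ that, together with $X_2^l$, determine $X_1^l$. Similarly, let $Y_j^l$ consist of $H(X_{S_j}|X_{S_j'})\le\Gamma M$ forms that, together with $X^l_{S_j'}$, determine $X^l_{S_j}$. Distribute them so that $Y^l_{jg}$ receives $M_{jg}\le M$ forms, independently of $l$. Let $Z_{jg}$ consist of $M-M_{jg}$ fresh uniform bits, and put $P^l_{jg}=(Y^l_{jg},Z_{jg})$. The support of this tuple is a $\cC$-code of size
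\[
2^{\Gamma JM+\Phi(X)}\ge2^{(\Gamma J+\tau)M-12}.\qedhere
\]
\end{proof}

\section{From closure systems to $(k,L)$-systems}\label{section: transfer}

A closure system gives a list $L$ if we repeat its elements with different multiplicities. The difficulty is that unrelated closure systems may have flats of the same sizes and admit larger codes. The following theorem overcomes this by adding $N$ auxiliary coordinates, which we call \emph{tags}.

\begin{theorem}\label{theorem: transfer}
Let $\cC$ be a closure system on $[r]$ with exponent $\theta>1$. Let $N,d,w,K$ be positive integers, and put $\delta=w/(\theta-1)$. Suppose that
\begin{equation}\label{eq: transfer conditions}
d+K\le N\le\theta d,\qquad(r+1)K\le d-w,\qquad K\ge\frac{\delta N^2}{d(N-d)}.
\end{equation}
Then some pair $(k,L)$ has exponent
\[
\alpha=\frac{N+w+\delta}{d+\delta}.
\]
\end{theorem}

We will use the identity $\theta\delta=w+\delta$.

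\subsection{The construction}

Let $q$ be large, and take a $\cC$-code $\cX\subset[\lfloor q^\delta\rfloor]^r$ of size $\Omega(q^{w+\delta})$. Then also $|\cX|\le q^{w+\delta}$. Put $d_0=d_1=d$, and $d_j=d-w$ for $j\ge2$.

To each pair $(x,y)\in\cX\times[q]^N$, we assign a word whose coordinates come in the groups listed below. If two pairs satisfy $\Agr(x,x')=S$ and $\Agr(y,y')=T$, then the last column gives the number of agreements in each group. We call it the \emph{count} of the group.

\begin{center}
\renewcommand{\arraystretch}{1.45}
\begin{tabular}{lll}
\hline
Group & Coordinates & Count\\
\hline
heavy & $y_j$, $j\in[N]$ & $\ell=|T|$\\
heavy & $x_i$, $i\in[r]$ & $\lambda_0=|S|$\\
heavy, one for each $i\in[r]$ & $(x_i,y_{[iK]})$ & $\lambda_i=\mathbf 1\{i\in S,\ [iK]\subset T\}$\\
light, one for each $0\le j\le r$ & $(x_J,y_U)$, $|J|=j$, $|U|=d_j$ & $\binom{\lambda_0}j\binom\ell{d_j}$\\
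light, one for each $i\in[r]$ & $(x_i,y_U)$, $[iK]\subset U$, $|U|=d$ & $\lambda_i\binom{\ell-iK}{d-iK}$\\
\hline
\end{tabular}
\end{center}

The last binomial coefficient is understood to be zero for $\ell<d$. Thus all light counts vanish when $\ell<d-w$, and $\lambda_i$ vanishes when $\ell<iK$.

We repeat each group many times. Assign distinct primes greater than $2^{N+r}$ to the light groups, and let $G$ be the product of these primes. The light group with prime $p$ is repeated $G/p$ times. Then choose multiplicities $W_r,\ldots,W_1,W_0,W$, in this order, for the groups with counts $\lambda_r,\ldots,\lambda_1,\lambda_0,\ell$. Each is chosen to be a multiple of $G$ that exceeds $2^{N+2}$ times the number of coordinates introduced before it, counted with multiplicity.

The total number of agreements is
\[
\Lambda(S,T)=W\ell+\sum_{i=0}^rW_i\lambda_i+\rho,
\]
where $\rho$ is the contribution of the light groups. Define
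\[
k=\Lambda([r],[N]),\qquad L=\{\Lambda(S,T):S\in\cC,\ T\subset[N]\}\setminus\{k\}.
\]
We have constructed $\Omega(q^{N+w+\delta})$ words of length $k$ whose pairwise agreements have sizes in $L$. Every coordinate takes at most $q^{d+\delta}$ values; for $|J|\ge2$, this follows from $|\cX|\le q^{w+\delta}$. Taking $q=\lfloor(n/k)^{1/(d+\delta)}\rfloor$, we obtain $m(n,k,L)=\Omega(n^\alpha)$.

\subsection{The upper bound}

Let $\ff$ be any nonempty $(k,L)$-system on $[n]$. Let $\ff^*$ and the closure system $\cM$ on $\Omega=[k]$ be given by Theorem~\ref{theorem: Furedi}. Take a uniformly random word $\bz\in\ff^*$, and put
\[
h(A)=H(\bz_A)/\log n,\qquad A\in\cM.
\]
Principal flats satisfy $h(A)\le1$. To finish the proof of Theorem~\ref{theorem: transfer}, it suffices to show that $h(\Omega)\le\alpha$.

For each flat $A$, choose $S\in\cC$ and $T\subset[N]$ with $|A|=\Lambda(S,T)$. This turns all the counts, and $\rho$, into functions on $\cM$. If $\nu$ is the light count with prime $p$, then $|A|\equiv(G/p)\nu(A)\pmod p$ for all flats $A$. M\"obius inversion has integer coefficients, so (M1) gives
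\begin{equation}\label{eq: principal}
1\le\widehat\nu(B)\le2^{N+r}\quad\Longrightarrow\quad B\text{ is principal}.
\end{equation}

The rest of the argument has five steps. In Step~1, we find flats that play the roles of the tags and of the coordinates $x_i$, the latter in an unknown order. In Step~2, we bound their entropies and settle the case where the tags have small entropy. In the remaining case, Step~3 shows that a principal flat cannot contain too many tags. This lets us identify the individual $x_i$ in Step~4, and apply the bound for $\cC$ in Step~5.

\medskip
\textbf{Step 1.} By Lemma~\ref{lemma: leading digit} with $Z=\Omega$, there are flats $Y_1,\ldots,Y_N$ such that $\ell=\sum_j\chi_{Y_j}$. Put $Y_U=\bigvee_{j\in U}Y_j$ and $Y=Y_{[N]}$. Then $\ell(A\cap Y)=\ell(A)$ for every flat $A$.

For a function $g$ on $\cM$, write $g'(A)=g(A)-g(A\cap Y)$. With $Z_0=\Omega\setminus Y$, we have
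\begin{equation}\label{eq: Z0}
|A\cap Z_0|=|A|-|A\cap Y|=\sum_{i=0}^rW_i\lambda_i'(A)+\rho'(A).
\end{equation}
Since $r\le N$, Lemma~\ref{lemma: leading digit} applies again. It gives flats $X_1,\ldots,X_{r'}$, $r'\le r$, with $\lambda_0'=\sum_j\chi_{X_j}$. Put $X_J=\bigvee_{j\in J}X_j$. No $X_j$ is contained in $Y$, because $\lambda_0'(Y)=0$. The flat $X_{[r']}\vee Y$ has $\ell=N$ and $\lambda_0=r'+\lambda_0(Y)=r$. Hence it has size $k$, that is,
\begin{equation}\label{eq: spanning}
X_{[r']}\vee Y=\Omega.
\end{equation}

\textbf{Step 2.} Call $J\subset[r']$ \emph{reduced} if no $J'\subset[r']$ with $|J'|<|J|$ satisfies $X_{J'}\vee Y=X_J\vee Y$. The empty set and all singletons are reduced.

\begin{claim}\label{claim: principal}
If $J$ is reduced and $|U|=d_{|J|}$, then $X_J\vee Y_U$ is principal.
\end{claim}

\begin{proof}
Let $j=|J|$. Applying Vandermonde's identity to $\lambda_0(A)=\lambda_0'(A)+\lambda_0(A\cap Y)$, we get
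\[
\binom{\lambda_0}j\binom\ell{d_j}=\sum_{|J'|=j,\ |U'|=d_j}\chi_{X_{J'}\vee Y_{U'}}+\sum_{|J'|<j}\chi_{X_{J'}}\,g_{J'},
\]
where each $g_{J'}(A)$ depends only on $A\cap Y$. By (M2), the second sum is a combination of functions $\chi_{X_{J'}\vee B}$ with $|J'|<j$ and $B\subset Y$. As $J$ is reduced, none of these flats equals $X_J\vee Y_U$. So the coefficient of $X_J\vee Y_U$ comes from the first sum and lies between $1$ and $2^{N+r}$. Now apply~\eqref{eq: principal}.
\end{proof}

Put $\eta=h(Y)/N$. Given a reduced $J$, use Lemma~\ref{lemma: Shearer} to choose $U$ of size $d_{|J|}$ with $h(Y_U)\ge d_{|J|}\eta$. Since conditioning reduces entropy,
\begin{equation}\label{eq: conditional bound}
h(X_J\vee Y)-h(Y)\le h(X_J\vee Y_U)-h(Y_U)\le1-d_{|J|}\eta.
\end{equation}
By~\eqref{eq: spanning}, some reduced $J$ has $X_J\vee Y=\Omega$. Hence
\[
h(\Omega)\le1+(N-d+w)\eta.
\]
If $\eta\le1/(d+\delta)$, the right-hand side is at most $\alpha$. So we may assume that
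\begin{equation}\label{eq: large eta}
\eta>\frac1{d+\delta}.
\end{equation}

\textbf{Step 3.} We show that every principal flat $A$ satisfies $\ell(A)<d+K$. Otherwise, there is $V\subset[N]$ with $|V|=d+K$ and $h(Y_V)\le1$. Put
\[
\mu_1=\frac{N-d}N,\qquad\mu_2=\frac{N-\mu_1(d+K)}d.
\]
Since $d+K\le N$, we have $\mu_2\ge1$. Consider the vector equal to $(1-\mu_1)/\mu_2$ on $V$ and to $1/\mu_2$ elsewhere. It lies in $[0,1]^N$ and has sum $d$, so it is a convex combination of indicator vectors of $d$-sets. Every $d$-set $U$ has $h(Y_U)\le1$, by Claim~\ref{claim: principal} with $J=\varnothing$.

Give $V$ weight $\mu_1$ and this convex combination weight $\mu_2$. Then Lemma~\ref{lemma: Shearer} yields $N\eta\le\mu_1+\mu_2=(N-\mu_1K)/d$. By~\eqref{eq: transfer conditions},
\[
\eta\le\frac1d\left(1-\frac{(N-d)K}{N^2}\right)\le\frac1d\left(1-\frac\delta d\right)\le\frac1{d+\delta},
\]
which contradicts~\eqref{eq: large eta}.

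\medskip
\textbf{Step 4.} For $i=0,\ldots,r$, we construct a set $Z_i\subset\Omega$ such that
\begin{equation}\label{eq: peeling}
|A\cap Z_i|=\sum_{j=i}^rW_j\lambda_j'(A)+\rho'(A)\qquad\text{for all }A\in\cM.
\end{equation}
For $i=0$, this is~\eqref{eq: Z0}. Given $Z_i$, Lemma~\ref{lemma: leading digit} provides a multiset $\cP_i$ of flats with
\[
\lambda_i'=\sum_{P\in\cP_i}\chi_P.
\]
Here $\cP_0$ consists of the flats $X_j$, and $|\cP_i|\le1$ for $i\ge1$. No member of $\cP_i$ is contained in $Y$, as $\lambda_i'(Y)=0$.

We claim that $\ell(P)<(i+1)K$ for every $P\in\cP_i$. Otherwise, choose $V$ of size $(i+1)K$ with $Y_V\subset P$, and $U\subset[N]\setminus V$ of size $d-iK$. Then $\ell(P\vee Y_U)\ge d+K$, so we contradict Step~3 once we show that $P\vee Y_U$ is principal. For $i=0$, this is Claim~\ref{claim: principal}. For $i\ge1$, fix $V_0\subset V$ of size $iK$. Since $\lambda_i'=\chi_P$, we have
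\[
\lambda_i'\binom{\ell-iK}{d-iK}=\sum_{U'\subset[N]\setminus V_0,\ |U'|=d-iK}\chi_{P\vee Y_{U'}}.
\]
The left-hand side differs from a light count by a function of $A\cap Y$. By (M2), that function does not affect the coefficient of $P\vee Y_U$. So~\eqref{eq: principal} applies, and the claim follows.

Now let $B$ be a flat contained in some $P\in\cP_i$. Then $\ell(B)<(i+1)K\le d-w$. Therefore $\rho$ and all $\lambda_j$ with $j>i$ vanish at both $B$ and $B\cap Y$, and~\eqref{eq: peeling} reads $|B\cap Z_i|=W_i\lambda_i'(B)$. For any flat $A$, apply inclusion--exclusion and (M3) to the flats $A\cap P$, $P\in\cP_i$. We obtain
\[
\Big|A\cap Z_i\cap\bigcup_{P\in\cP_i}P\Big|=W_i\lambda_i'(A).
\]
Thus $Z_{i+1}=Z_i\setminus\bigcup_{P\in\cP_i}P$ satisfies~\eqref{eq: peeling} with $i+1$ in place of $i$.

\medskip
\textbf{Step 5.} For $i\in[r]$, put $Q_i=P\vee Y$ if $\cP_i=\{P\}$, and $Q_i=Y$ if $\cP_i$ is empty. Since $\lambda_i(\Omega)=1$, we have $\lambda_i(Y)=0$ in the first case and $\lambda_i(Y)=1$ in the second. In both cases, $\lambda_i=\chi_{Q_i}$ on the flats containing $Y$.

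For such a flat $A$, the chosen pair $(S,T)$ has $T=[N]$, and so
\[
\{i:Q_i\subset A\}=S\in\cC.
\]
Consequently, for every value of $\bz_Y$, the conditional support of $(\bz_{Q_1},\ldots,\bz_{Q_r})$ is a $\cC$-code. Moreover, on the flats containing $Y$,
\[
\sum_{i=1}^r\chi_{Q_i}=\lambda_0=\lambda_0(Y)\chi_Y+\sum_{j=1}^{r'}\chi_{X_j\vee Y}.
\]
These flats form a closure system, so the expansion is unique. Hence the list $Q_1,\ldots,Q_r$ consists of the flats $X_j\vee Y$ and copies of $Y$. By~\eqref{eq: spanning}, its join is $\Omega$. By~\eqref{eq: conditional bound} with $|J|\le1$, we have $h(Q_i)-h(Y)\le1-d\eta$ for every $i$.

Property (E1) of $\cC$ now gives
\[
h(\Omega)\le N\eta+\theta(1-d\eta).
\]
As $N\le\theta d$, the right-hand side is nonincreasing in $\eta$. By~\eqref{eq: large eta}, it is at most $(N+\theta\delta)/(d+\delta)=\alpha$. This completes the proof of Theorem~\ref{theorem: transfer}.\qed

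\section{Proof of the main theorem}\label{section: main proof}

\begin{proof}[Proof of Theorem~\ref{theorem: main}]
Let $C\ge1$ be an absolute constant such that both polynomials in Theorem~\ref{theorem: closure} are at most $(\sigma+\beta+2)^C$. Put $c=1/(48C)$.

For $\alpha=1$, take $k=1$ and $L=\{0\}$. Assume that $\alpha>1$. From now on, implied constants may depend on $\alpha$ and on a fixed algorithm for it. Let $w$ be a large integer, and put
\[
d=\left\lfloor\frac{w^2}{\alpha-1}\right\rfloor-1,\qquad
\delta=\frac{w^2}{\alpha-1}-d\in[1,2),\qquad
N=d+w^2-w,\qquad
\theta=1+\frac w\delta.
\]
Then $\delta=w/(\theta-1)$, $w/2<\theta\le w+1$, and
\begin{equation}\label{eq: target}
\frac{N+w+\delta}{d+\delta}=1+\frac{w^2}{d+\delta}=\alpha.
\end{equation}

We first construct a closure system with exponent $\theta$ on at most $2w$ elements. Consider a Turing machine that receives $w$ and $d$ in binary and successively computes integers $n_0,n_1,\ldots$ with
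\[
1\le4^j\theta-n_j\le3.
\]
It prints the digits $b_j=n_j-4n_{j-1}$, $j\ge1$. These lie in $\{1,\ldots,11\}$ and satisfy
\[
\theta=n_0+\tau,\qquad\tau=\sum_{j\ge1}b_j4^{-j}.
\]
To find $n_j$, it is enough to approximate $4^j\theta$ within $1/2$, round to the nearest integer, and subtract $2$. For fixed $w$ and $d$, the derivative of $\theta$ with respect to $\alpha$ is $O(w^3)$, so this requires $2j+3\log w+O(1)$ bits of $\alpha$. The remaining arithmetic takes time polynomial in $j+\log w$. Hence the $j$th digit is printed in time $O((2^jw)^{3c})$.

By Lemma~\ref{lemma: simulation}, a reversible machine of size $\sigma=O(\log w)$ prints these digits with $T_j=O((2^jw)^{12c})$. Since $24c<1$, its cost is $\beta=O(w^{24c})$. Theorem~\ref{theorem: closure} and the choice of $c$ give a closure system on $O(\sqrt w)$ elements with exponent $E+\tau$, where $E=O(\sqrt w)$ is an integer. For large $w$ we have $E\le n_0\le w$. Adding $n_0-E$ free elements, we obtain a closure system with exponent $\theta$ on $r\le2w$ elements.

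Finally, put $K=\lceil2N^2/(d(N-d))\rceil$. As $w\to\infty$, we have $d\sim w^2/(\alpha-1)$, $N/d\to\alpha>1$ and $\theta\to\infty$, while $K$ stays bounded. So all conditions in~\eqref{eq: transfer conditions} hold for sufficiently large $w$. By Theorem~\ref{theorem: transfer} and~\eqref{eq: target}, some pair $(k,L)$ has exponent $\alpha$.
\end{proof}

\end{document}
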